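\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assump}[thm]{Assumption}

\title{Points of infinite order on abelian covers of curves}
\author{Claude}
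\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A point $x$ on a curve and a character $\chi$ of finite order of the fundamental group determine a point on the $\chi$-part of the Jacobian of a cyclic cover. We prove that this point has infinite order for all but finitely many $\chi$ with nonzero $\chi$-part, provided that $x$ is not a critical point of a map to $\Gm$ or to an abelian variety. The proof uses $p$-adic integration at the primes dividing the order of $\chi$. As examples, we find the exact rank of the Gross--Rohrlich fibre on the Fermat curve of every degree and prove the transcendence of values of the incomplete beta function.
\end{abstract}

\maketitle

\section{Introduction}

In 1978, Gross and Rohrlich~\cite{GR} found points of infinite order on the Jacobians of Fermat curves. For a prime $N>7$, they showed that two points above the primitive sixth roots of unity give a rational point of infinite order on the Jacobian of $w^N=t^a(1-t)^b$, whenever this curve is not hyperelliptic. Coleman~\cite{Col89} later studied torsion points on abelian covers of $\PP^1\setminus\{0,1,\infty\}$ with his theory of $p$-adic integration~\cite{Col85}. With Tamagawa and Tzermias~\cite{CTT}, he went on to determine the cuspidal torsion packet of the Fermat curve.

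The Jacobian of an abelian cover splits, up to isogeny, according to the characters of the covering group, and a point of infinite order may well be torsion on most of the factors. This raises the problem of deciding for which characters the component of a given point has infinite order. For towers of number fields, problems of this kind have been studied intensively. Examples are Rohrlich's nonvanishing theorem for twisted $L$-values~\cite{Roh} and Mazur's conjecture on Heegner points, proved by Cornut~\cite{Cor} and Vatsal~\cite{Vat}. We are not aware of a comparable theorem for the abelian covers of a curve.

Here we prove such a theorem for every curve over $\Qbar$, projective or not. Suppose that $x$ is not a critical point of a nonconstant map from the curve to $\Gm$ or to an abelian variety. We show that \emph{the component of the fibre above $x$ has infinite order for all but finitely many of the characters that occur in the Jacobians of the covers} (Theorem~\ref{thm:main}). There is no restriction on the primes dividing the order of the character. The hypothesis holds at every point of a projective curve with simple Jacobian, and at every irrational point of $\PP^1\setminus\{0,1,\infty\}$. It cannot be dropped. For covers of the line we also give an explicit criterion. It shows, for instance, that the points above a primitive sixth root of unity on the Fermat curve of genus $\gamma$ generate a group of rank $2\gamma$, or $2\gamma-2$ if the degree is divisible by $3$.

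In Section~\ref{sec:covers}, we state the main theorem and show that short linear relations in a fibre come from critical points. In Section~\ref{sec:tiny}, we show that torsion forces such a relation if the cover is sufficiently wild near $x$ at some place. Such a place is produced in Section~\ref{sec:place}. In Section~\ref{sec:proof}, we finish the proof and compare it with other approaches. We end with examples in Section~\ref{sec:examples}.

\section{Cyclic covers}\label{sec:covers}

Let $X$ be a smooth projective connected curve of genus $g$ over $\Qbar$, with Jacobian $J$. Let $S$ be a finite set of points of $X$, possibly empty. We put $U=X\setminus S$ and fix $x\in U(\Qbar)$. By a \emph{character} we mean an element of $H^1(U,\mu_m)=\Hom(\pi_1(U),\mu_m)$ for some $m$. A character $\chi$ of order $N>1$ defines a cover $Y\to X$ of smooth projective curves, unramified over $U$, whose group $G$ is cyclic of order $N$. We view $\chi$ as a faithful character of $G$ and extend it linearly to $\QQ[G]$.

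\begin{defn}
Let $y\in Y$ be a point above $x$. For each prime $\ell\mid N$, let $\sigma_\ell\in G$ be an element of order $\ell$. We define
\[
\varepsilon=\prod_{\ell\mid N}(\sigma_\ell-1)\in\ZZ[G],\qquad
A_\chi=\varepsilon\Jac(Y),\qquad P_\chi=[\varepsilon y]\in A_\chi(\Qbar).
\]
\end{defn}

\begin{rem}\label{rem:field}
The ideal $\varepsilon\QQ[G]$ is the factor $\QQ(\zeta_N)$ of $\QQ[G]$ that corresponds to the faithful characters. So for any nonzero $\delta\in\ZZ[G]$ in this ideal, $P_\chi$ is torsion if and only if $[\delta y]$ is torsion. In particular, this condition does not depend on our choices. If $\chi$ is ramified at $r$ points, then $H_1(A_\chi,\QQ)$ has dimension $2g-2+r$ over $\QQ(\zeta_N)$.
\end{rem}

\begin{assump}\label{ass}
Every nonconstant morphism from $U$ to $\Gm$ or to an abelian variety has nonzero derivative at $x$.
\end{assump}

\begin{exmp}\label{ex:ass}
If $S$ is empty and $J$ is simple, then every point satisfies Assumption~\ref{ass}, since $X\to J$ is an immersion. If $U=\PP^1\setminus\{0,1,\infty\}$, then the units on $U$ are the functions $ct^m(1-t)^n$, so the assumption holds if and only if $x\notin\QQ$.
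\end{exmp}

Our main result is the following.

\begin{thm}\label{thm:main}
Suppose that $x$ satisfies Assumption~\ref{ass}. Then there are only finitely many characters $\chi$ such that $A_\chi\neq0$ and $P_\chi$ is torsion.
\end{thm}

\begin{rem}
The assumption cannot be omitted. On $w^N=t(1-t)$, the points above $t=1/2$ are hyperelliptic branch points, so their differences are torsion for every $N$. Similarly, if $x$ is a ramification point of a double cover from $X$ to an elliptic curve, then $P_\chi$ is torsion for every $\chi$ pulled back from that elliptic curve.
\end{rem}

We begin with the geometric part of the proof. Let $\nu=\nu(N)$ denote the number of distinct prime factors of $N$.

\begin{prop}\label{prop:geom}
Suppose that $x$ satisfies Assumption~\ref{ass}, that $A_\chi\ne0$ and that $N\geq4^{\nu+2}$. Let $\delta\in\ZZ[G]$ satisfy $\chi(\delta)\neq0$, and suppose that the absolute values of its coefficients have sum at most $2^{\nu+2}$. Then the divisor $\delta y$ is not principal.
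\end{prop}

\begin{proof}
Suppose that $\delta y$ is the divisor of a function $u$. Then $u$ is nonconstant of degree at most $d=2^{\nu+1}$. Let $F\subset\Qbar(Y)$ be the field generated over $\Qbar$ by the translates $u_1,\dots,u_N$ of $u$ under $G$. It defines a curve $Z$ with an action of $G$ and an equivariant map $q\colon Y\to Z$ of some degree $m\leq d$.

If $\tau\in G$ fixes the divisor $\delta y$, then $(\tau-1)\delta=0$, because $G$ acts freely on the fibre above $x$. Applying $\chi$ gives $\tau=1$. In particular, $G$ acts faithfully on $Z$.

First, we bound the genus of $Z$. Let $F_i=\Qbar(u_1,\dots,u_i)$ have genus $g_i$. The functions $u_1,\dots,u_i$ all have the same degree $d_i\le d$ in $F_i$. We claim that $g_i\leq(d_i-1)^2$, which is clear for $i=1$. Put $k=[F_{i+1}:F_i]$, so that $d_{i+1}=kd_i$. Castelnuovo's inequality~\cite[Thm.~3.11.3]{Sti}, applied to the subfields $F_i$ and $\Qbar(u_{i+1})$ of $F_{i+1}$, gives
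\[
g_{i+1}\leq k(d_i-1)^2+(k-1)(kd_i-1)=(kd_i-1)^2-k(k-1)d_i(d_i-1).
\]
This proves the claim, so $Z$ has genus at most $(d-1)^2$.

By Wiman's theorem (see~\cite{Har}), an automorphism of a curve of genus $\gamma\geq2$ has order at most $4\gamma+2$. Since $N\geq4d^2$, the genus of $Z$ is $0$ or $1$. In genus $1$, the group $G$ acts by translations, because $N>6$. In genus $0$, it acts by rotations of a suitable coordinate $z$. In both cases, a point of $Z$ is either fixed by $G$ or has trivial stabilizer, and $G$ acts trivially on $\Jac(Z)$. As $A_\chi\neq0$, it follows that $m>1$.

Next, we find a critical point. Since $\delta y$ is not $G$-invariant, $u$ has a zero or pole $z_0\in Z$ with trivial stabilizer. The set $q^{-1}(z_0)$ is contained in the orbit $Gy$, so it consists of a single point. Therefore the induced map $q_0\colon X\to Z/G$, which has degree $m$, is totally ramified at $x$.

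If $Z$ has genus $1$, then so does $Z/G$, which contradicts Assumption~\ref{ass}. If $Z$ has genus $0$, then $q_0$ is the function $z^N$. Its order at any point of $U$ is divisible by $N$, because $Y\to X$ is unramified there. Since its degree is $m<N$, it is a unit on $U$. This again contradicts Assumption~\ref{ass}.
\end{proof}

\section{Tiny integrals}\label{sec:tiny}

In this section we fix a prime $p$ and an embedding $\Qbar\to\CC_p$. We write $\cO$ for the ring of integers of $\CC_p$, normalize $|p|=1/p$, and put
\[
\varrho=p^{-1/(p-1)}.
\]
Recall that $|\zeta-1|=\varrho$ for a primitive $p$-th root of unity $\zeta$, and that $|k+1|\geq\varrho^k$ for all integers $k\geq0$.

An abelian variety $B$ over $\Qbar$ has a semiabelian model over the integers of a finite extension of $\QQ_p$. The formal group $\cG$ of this model is a connected $p$-divisible group. Its generic fibre $B_+$ is an open subgroup of $B^{an}$, isomorphic to an open unit polydisc centred at $0$. For $P\in B_+$, we let $\|P\|$ denote the largest absolute value of a coordinate of $P$. We will use the following standard facts.

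\begin{prop}\label{prop:formal}\mbox{ }
\begin{enumerate}
\item We have $\|P\pm Q\|\leq\max\{\|P\|,\|Q\|\}$ for all $P,Q\in B_+$.
\item If $P\in B_+$ is torsion and $\|P\|<\varrho$, then $P=0$.
\item An analytic map from an open disc to $B^{an}$ whose image contains $0$ takes its values in $B_+$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) holds because the group law has integral coefficients. The formal logarithm has integral derivatives, so its coefficients of degree $k$ have absolute value at most $|k|^{-1}$. Hence $\|\log P\|=\|P\|$ if $\|P\|<\varrho$, which gives (2).

For (3), we use Raynaud's uniformization~\cite{BL}. A disc is simply connected, so the map lifts to the Raynaud extension, which is an extension of an abelian variety $B'$ with good reduction by a torus. The reduction of $B'$ contains no rational curves, so the image of the disc in $B'$ lies in $B'_+$. Over $B'_+$ the torsor under the torus is trivial. Finally, a unit $f$ on an open disc that takes the value $1$ somewhere satisfies $|f-1|<1$ everywhere.
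\end{proof}

For a holomorphic $1$-form $\omega$ on $Y$ and a divisor $E$ whose class lies in $\Jac(Y)_+$, we put $\int_E\omega=\langle\omega,\log[E]\rangle$. This is additive in $E$, vanishes if $[E]$ is torsion, and satisfies $\int_{\tau E}\omega=\int_E\tau^*\omega$ for $\tau\in G$. By Proposition~\ref{prop:formal}(3), the integral between two points in the image of an open disc is obtained by integrating a power series, as in~\cite{Col85}. Such an integral is called \emph{tiny}.

Now let $D\subset U^{an}$ be an open unit disc, with a coordinate $t$ such that $t(x)=0$. Over $D$, the torsor attached to an element $\psi\in H^1(U,\mu_{p^n})$ has an equation
\[
z^{p^n}=f(t),
\]
where $f$ is a unit on $D$ with $f(0)=1$. All coefficients of such a unit lie in $\cO$, and $f$ is unique up to the $p^n$-th power of a unit.

\begin{defn}\label{def:steep}
We define a homomorphism $h\colon H^1(U,\mu_{p^n})\to\cO/p^n$ by $h(\psi)=f'(0)$. Let $\chi$ have order $N=p^nN'$, with $n\geq1$ and $p\nmid N'$. We say that $\chi$ is \emph{steep} on $D$ if $h(\chi^{N'})\neq0$ and its absolute value $\kappa$ satisfies
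\[
\kappa^2\geq p^{-n}\varrho^{-p/2}.
\]
\end{defn}

Note that $\varrho^{-p/2}=p^{p/(2p-2)}\leq p$, so the inequality always holds if $\kappa=1$. Let $\Delta$ denote the open disc $|z-1|<\varrho^{1/2}$. It is a multiplicative group containing $\zeta$.

\begin{prop}\label{prop:disc}
Suppose that $\chi$ is steep on $D$. Then there are an element $\sigma\in G$ of order $p$ and an analytic map $\iota\colon\Delta\to Y^{an}$ such that
\[
\iota(1)=y,\qquad\iota(\zeta z)=\sigma\iota(z).
\]
The image of $\iota$ lies above the disc $|t|<\kappa$.
\end{prop}

\begin{proof}
Let $z^{p^n}=f$ be the equation of $\chi^{N'}$ over $D$. Write $f'/f=\sum_{k\geq0}f_kt^k$, so that $|f_k|\leq1$ and $|f_0|=\kappa$. We put
\[
\lambda(t)=p^{1-n}\sum_{k\geq0}\frac{f_k}{k+1}t^{k+1},\qquad
\rho=p^{1-n}\varrho^{p/2}/\kappa.
\]
Since $p=\varrho^{1-p}$, steepness says exactly that $\rho\leq\varrho\kappa$. So for $k\geq1$ we have
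\[
\left|\frac{f_k}{k+1}\right|\rho^k\leq(\rho/\varrho)^k\leq\kappa^k\leq|f_0|.
\]
Thus the linear term of $\lambda$ dominates, and $\lambda$ maps the disc $|t|<\rho$ isomorphically onto the open disc of radius $p^{n-1}\kappa\rho=\varrho^{p/2}$ around $0$.

This radius is at most $\varrho$. Hence $W=\exp\lambda$ is an isomorphism from the disc $|t|<\rho$ onto the disc $|W-1|<\varrho^{p/2}$. Comparing logarithmic derivatives gives $W^{p^{n-1}}=f$.

For $z\in\Delta$ we have $|z^p-1|<\varrho^{p/2}$, so we may define $t(z)=W^{-1}(z^p)$. Then $z^{p^n}=f(t(z))$ and $t(\zeta z)=t(z)$. This gives an equivariant map from $\Delta$ to the subcover of $Y$ of degree $p^n$.

Over $U$, the curve $Y$ is the fibre product of this subcover and the subcover of degree $N'$. The latter has a section over $D$, by the binomial series. Combining the two maps gives $\iota$, and we obtain $\iota(1)=y$ after translating by an element of $G$.
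\end{proof}

\begin{prop}\label{prop:principal}
Suppose that $\chi$ is steep on $D$ and that $P_\chi$ is torsion. Let $\sigma$ be as in Proposition~\ref{prop:disc} and put
\[
\delta=(\sigma-1)^3\prod_{\ell\mid N'}(\sigma_\ell-1).
\]
Then the divisor $\delta y$ is principal.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:formal}(3), the map $\phi(z)=[\iota(z)-y]$ sends $\Delta$ into $\Jac(Y)_+$. We define $\Psi\colon\Delta^3\to\Jac(Y)_+$ by
\[
\Psi(z_1,z_2,z_3)=\sum_{I\subset\{1,2,3\}}(-1)^{3-|I|}\,\phi\Big(\prod_{i\in I}z_i\Big).
\]
Each coordinate of $\Psi$ is bounded by $1$ on $\Delta^3$ and vanishes when some $z_i$ equals $1$. So every monomial in its expansion at $(1,1,1)$ is divisible by $(z_1-1)(z_2-1)(z_3-1)$. It follows that
\[
\big\|[(\sigma-1)^3y]\big\|=\|\Psi(\zeta,\zeta,\zeta)\|\leq(\varrho/\varrho^{1/2})^3=\varrho^{3/2}.
\]
Replacing $\iota$ by $\tau\iota$ gives the same bound for $(\sigma-1)^3\tau y$, for all $\tau\in G$. By Proposition~\ref{prop:formal}(1), we get $\|[\delta y]\|<\varrho$. Since $[\delta y]$ is torsion by Remark~\ref{rem:field}, it vanishes by Proposition~\ref{prop:formal}(2).
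\end{proof}

For covers of the line we can evaluate a tiny integral directly. This gives a criterion that needs neither Assumption~\ref{ass} nor a lower bound on $N$.

\begin{thm}\label{thm:line}
Let $e_1,\dots,e_s\in\Qbar$ be distinct, and let $\chi$ be the character of the cover
\[
w^N=\prod_{i=1}^s(t-e_i)^{a_i},\qquad 0<a_i<N,\quad\gcd(N,a_1,\dots,a_s)=1.
\]
Assume that $s\geq3$, or that $s=2$ and $a_1+a_2\neq N$. Suppose that for some prime $p\mid N$ and some embedding $\Qbar\to\CC_p$ we have $|x-e_i|=1$ for all $i$ and
\[
\Big|\sum_{i=1}^s\frac{a_i}{x-e_i}\Big|^2\geq|N|\,p^{p/(2p-2)}.
\]
Then $P_\chi$ has infinite order.
\end{thm}

\begin{proof}
Let $\kappa$ denote the absolute value of the sum, so that $1\geq\kappa>|N|^{1/2}$. Replacing every $a_i$ by $N-a_i$ changes neither $Y$ nor $\kappa$. So we may assume that $\sum a_i<(s-1)N$. Then
\[
\omega=\frac{w\,dt}{\prod(t-e_i)}
\]
is holomorphic on $Y$, and $\tau^*\omega=\chi(\tau)\omega$ for $\tau\in G$. The character $\chi$ is steep on the disc $|t-x|<1$. Let $\sigma$ and $\iota$ be as in Proposition~\ref{prop:disc}.

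We now find a primitive of $\omega$ above the disc $|t-x|<\kappa$. On this disc, the function
\[
\theta=\frac1w\frac{dw}{dt}=\frac1N\sum_{i=1}^s\frac{a_i}{t-e_i}
\]
has constant absolute value $\kappa/|N|$. So the operator $L=\theta^{-1}d/dt$ has norm at most $|N|/\kappa^2<1$ on bounded analytic functions. We put
\[
R_0=\frac1{\theta\prod(t-e_i)},\qquad R=\sum_{k\geq0}(-L)^kR_0.
\]
Then $(1+L)R=R_0$, which means that $d(wR)=\omega$. As $|R_0|$ is constant, we also have $|R(x)|=|R_0(x)|\neq0$. Integrating along $\iota$ gives
\[
\int_y^{\sigma y}\omega=(\chi(\sigma)-1)\,w(y)R(x)\neq0.
\]
Taking $\sigma_p=\sigma$, we conclude that
\[
\int_{\varepsilon y}\omega=\prod_{\ell\mid N'}(\chi(\sigma_\ell)-1)\int_y^{\sigma y}\omega\neq0.\qedhere
\]
\end{proof}

\begin{rem}
In Coleman's theory, the constant of integration is determined by a lift of Frobenius, which moves points within discs and has no eigenvalue $1$ on cohomology. The automorphism $\sigma$ plays this role above, although the cover need not have good reduction.
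\end{rem}

\section{Choosing a place}\label{sec:place}

Throughout this section, $x$ satisfies Assumption~\ref{ass}. Let $K$ be a number field over which $X$, $x$, the points of $S$ and the endomorphisms of $J$ are defined, and put $\Gamma=\Gal(\Qbar/K)$. We map $X$ to $J$ by sending $x$ to $0$. Let $t_0$ be a local coordinate at $x$ defined over $K$, and let $\partial$ be the tangent vector $d/dt_0$ at $x$. We write $\cU$ for the finitely generated group of units on $U$ modulo constants. By Assumption~\ref{ass}, the homomorphisms
\begin{equation}\label{eq:inj}
\End(J)\to\Lie(J),\quad e\mapsto e\partial,\qquad\quad
\cU\to K,\quad f\mapsto\partial f/f(x)
\end{equation}
are injective. So they remain injective after tensoring with $\QQ_p$ over $\ZZ$. For almost all $p$, they also remain injective modulo $p$, with respect to fixed $\cO_K$-lattices in the targets.

For each prime $p$ and each embedding $v\colon K\to\CC_p$, we fix an extension of $v$ to $\Qbar$. We also fix a disc $D_v\subset U^{an}$ around $x$ with coordinate $t=t_0/b_v$, where $b_v\in\CC_p^\times$ is small enough. For almost all $p$, we take $D_v$ to be the residue disc of $x$, and $b_v=1$. Let
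\[
T=\varprojlim H^1(U,\mu_{p^n}),\qquad T_0=\Hom(T_pJ,\ZZ_p(1))\subset T.
\]
Then $T/p^nT=H^1(U,\mu_{p^n})$, and $T_0$ consists of the classes that are unramified along $S$. In the limit, Definition~\ref{def:steep} gives a $\ZZ_p$-linear map
\[
h_v\colon T\to\cO.
\]
On the Kummer class of $f\in\cU$, it takes the value $b_v\cdot v(\partial f/f(x))$.

To describe $h_v$ on $T_0$, we use the Hodge--Tate map. Let $\cG$ be the formal group of $J$ at $v$, and let $\omega_\cG$ be its $\cO$-module of invariant differentials. By Cartier duality, the restriction of $\xi\in T_0$ to $T_p\cG$ is a homomorphism $\cG[p^\infty]\to\mu_{p^\infty}$ over $\cO$. Every such homomorphism arises in this way, because $T_p\cG$ is saturated in $T_pJ$. We let $\dlog\xi\in\omega_\cG$ denote the pullback of $dz/z$. Note that $\dlog(\xi\circ e)=e^*\dlog\xi$ for $e\in\End(J)$.

\begin{thm}[Tate, Fargues]\label{thm:HT}
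The elements $\dlog\xi$ with $\xi\in T_0$ span $\omega_\cG\otimes\CC_p$. If $p$ is odd, then the $\cO$-module that they generate contains $p^{1/(p-1)}\omega_\cG$.
\end{thm}

\begin{proof}
See \cite[\S4]{Tat} and \cite[Thm.~II.1.1]{Far}.
\end{proof}

The next proposition is a local form of Coleman's description~\cite{Col84} of this map by logarithmic differentials.

\begin{prop}\label{prop:dlog}
For $\xi\in T_0$ we have $h_v(\xi)=\pm b_v\langle\dlog\xi,\partial\rangle$.
\end{prop}

\begin{proof}
Up to sign, the torsor attached to $\xi$ modulo $p^n$ is the restriction to $X$ of the pushout of $[p^n]\colon J\to J$ along $\xi$. Over $J_+$, this pushout is the generic fibre of the pushout of $[p^n]\colon\cG\to\cG$.

The latter is a $\mu_{p^n}$-torsor over a local ring of integral power series. So it has an equation $z^{p^n}=F$ with $F$ a unit. Its pullback along $[p^n]$ is canonically trivial. Hence $F\circ[p^n]=\Phi^{p^n}$ for a unit $\Phi$ whose restriction to $\cG[p^n]$ is $\Phi(0)\xi^{\pm1}$.

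Since $[p^n]$ acts as $p^n$ on the cotangent space, we have at the origin
\[
dF/F=d\Phi/\Phi\equiv\pm\dlog\xi\pmod{p^n}.
\]
By Proposition~\ref{prop:formal}(3), the disc $D_v$ maps into $J_+$. So in Definition~\ref{def:steep} we may take $f$ to be the pullback of $F/F(0)$. Letting $n\to\infty$ gives the result.
\end{proof}

\begin{thm}[Faltings, Zarhin]\label{thm:FZ}
For every $p$, the $\Gamma$-module $T_pJ\otimes\QQ_p$ is semisimple with endomorphism ring $\End(J)\otimes\QQ_p$. For almost all $p$, the $\Gamma$-module $J[p]$ is semisimple with endomorphism ring $\End(J)/p$.
\end{thm}

\begin{proof}
See \cite{Fal} and \cite{Zar}.
\end{proof}

We can now show that the maps $h_v$ cannot all be small on a Galois orbit.

\begin{prop}\label{prop:place}
There are real numbers $c_p\geq0$, equal to $1/8$ for almost all primes $p$, with the following property. For every $\xi\in T\setminus pT$, there are $v\colon K\to\CC_p$ and $\gamma\in\Gamma$ such that
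\[
|h_v(\gamma\xi)|\geq p^{-c_p}.
\]
\end{prop}

\begin{proof}
Let $\Div^0_S$ be the group of divisors of degree zero supported on $S$. Taking the divisor of a Kummer generator gives an exact sequence
\begin{equation}\label{eq:res}
0\to H^1(X,\mu_m)\to H^1(U,\mu_m)\to\Div_S^0/m\to0
\end{equation}
of $\Gamma$-modules, with trivial action on the last term. Suppose that $\psi\in H^1(U,\mu_m)$ is $\Gamma$-invariant, and let $E\in\Div^0_S$ represent its image. A Kummer generator of $\psi$ has divisor $E-mE'$. The class of $E'$ depends only on $\psi$ and $E$, so it is $\Gamma$-invariant. Thus
\begin{equation}\label{eq:kummer}
[E]\in mJ(K).
\end{equation}
Recall also that $\cU$ is the kernel of $\Div_S^0\to J(K)$ and that $J(K)$ is finitely generated.

First, let $p$ be any prime. Let $V\subset T\otimes\QQ_p$ be the space of all $\xi$ with $h_v(\gamma\xi)=0$ for all $v$ and $\gamma$. It is stable under $\Gamma$, and we claim that it is zero.

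By Theorem~\ref{thm:FZ}, there is an $e\in\End(J)\otimes\QQ_p$ such that
\[
V\cap(T_0\otimes\QQ_p)=\{\xi\circ e:\xi\in T_0\otimes\QQ_p\}.
\]
Proposition~\ref{prop:dlog} gives $\langle\dlog\xi,e\partial\rangle=0$ for all $\xi\in T_0$ and all $v$. By Theorem~\ref{thm:HT}, the vector $e\partial$ vanishes at every $v$, so it vanishes in $\Lie(J)\otimes_\QQ\QQ_p$. Hence $e=0$ by \eqref{eq:inj}.

It now follows from \eqref{eq:res} that $\Gamma$ acts trivially on $V$. Let $\xi\in V\cap T$. By \eqref{eq:kummer}, its image in $\Div_S^0\otimes\ZZ_p$ maps to zero in $J(K)\otimes\ZZ_p$, so it is the divisor of some $f\in\cU\otimes\ZZ_p$. The difference between $\xi$ and the Kummer class of $f$ lies in $T_0^\Gamma$, which is zero because $J(K)$ has finite torsion subgroup. Since $h_v(\xi)=0$ for all $v$, we get $f=0$ from \eqref{eq:inj}. This proves that $V=0$.

Consequently, the open sets $\{\xi:|h_v(\gamma\xi)|>p^{-c}\}$ cover $T\setminus pT$ as $v$, $\gamma$ and $c$ vary. This set is compact, so some constant $c_p$ has the required property.

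Next, let $p$ be large. In particular, assume that $p\geq11$, that $p$ is unramified in $K$, and that neither $J(K)$ nor its quotient by the image of $\Div^0_S$ has $p$-torsion. The elements $\xi\in T$ with $|h_v(\gamma\xi)|<p^{-1/8}$ for all $v$ and $\gamma$ form a $\Gamma$-stable subgroup containing $pT$. We have to show that its image $\overline V$ in $T/pT$ is zero.

By Theorem~\ref{thm:FZ}, the space $\overline V\cap(T_0/pT_0)$ is the image of $\xi\mapsto\xi\circ e$ for some $e\in\End(J)$. So $|\langle\dlog\xi,e\partial\rangle|<p^{-1/8}$ for all $\xi\in T_0$ and all $v$. Theorem~\ref{thm:HT} gives
\[
|\langle\omega,e\partial\rangle|<p^{-1/8+1/(p-1)}<1\qquad\text{for all }\omega\in\omega_\cG.
\]
Thus $e\partial$ vanishes modulo every prime of $K$ above $p$. Hence $e\in p\End(J)$ by \eqref{eq:inj}, and the intersection is zero.

As before, $\Gamma$ acts trivially on $\overline V$. Let $\psi\in\overline V$. By \eqref{eq:kummer} and our choice of $p$, its image in $\Div^0_S/p$ is the divisor of some $f\in\cU$. Since $J(K)[p]=0$, the element $\psi$ is the Kummer class of $f$. Then $\partial f/f(x)$ vanishes modulo every prime above $p$. So $f$ is a $p$-th power by \eqref{eq:inj}, and $\psi=0$.
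\end{proof}

\section{Proof of the main theorem and comparison with other approaches}\label{sec:proof}

\subsection{The proof and two consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are finitely many characters of each order, and $N\geq4^{\nu(N)+2}$ for all but finitely many $N$. So let $\chi$ have order $N\geq4^{\nu(N)+2}$, with $A_\chi\neq0$ and $P_\chi$ torsion. It suffices to bound $N$.

Let $p$ be a prime factor of $N$ and write $N=p^nN'$ with $p\nmid N'$. The character $\chi^{N'}$ has order $p^n$, so it is the reduction of some $\xi\in T\setminus pT$. Choose $v$ and $\gamma$ as in Proposition~\ref{prop:place}. Since $x$ is defined over $K$, the character $\gamma\chi$ satisfies the same hypotheses as $\chi$, so we may assume that $\gamma=1$.

Suppose that $n\geq2c_p+p/(2p-2)$. Then $\chi$ is steep on $D_v$. By Proposition~\ref{prop:principal}, the divisor $\delta y$ is principal over $\CC_p$, and hence over $\Qbar$. But $\chi(\delta)\neq0$, and the absolute values of the coefficients of $\delta$ have sum at most $8\cdot2^{\nu-1}=2^{\nu+2}$. This contradicts Proposition~\ref{prop:geom}. Therefore
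\[
n<2c_p+\frac{p}{2p-2}.
\]
For almost all $p$, the right-hand side is at most $1/4+3/4=1$, so these primes do not divide $N$. The exponents of the remaining primes are bounded, and the theorem follows.
\end{proof}

\begin{cor}\label{cor:rank}
Let $\widetilde Y\to X$ be an abelian cover that is unramified over $U$. The differences of the points above $x$ generate a subgroup of $\Jac(\widetilde Y)$ whose rank is the number of nontrivial characters $\chi$ of the cover for which $P_\chi$ has infinite order. In particular, if $S$ is empty, $g\geq2$ and $x$ satisfies Assumption~\ref{ass}, then this rank is at least $\deg(\widetilde Y/X)-C$, where $C$ depends only on $X$ and $x$.
\end{cor}

\begin{proof}
After tensoring with $\QQ$, the subgroup is a quotient of the augmentation ideal of the rational group ring. This ideal is a product of fields $\QQ(\zeta_N)$, one for each Galois orbit of nontrivial characters. The image of the factor attached to $\chi$ is generated by the pullback of $P_\chi$, and pullback on Jacobians has finite kernel. This gives the first statement. The second follows from Theorem~\ref{thm:main}, as $A_\chi\neq0$ for all $\chi\neq1$.
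\end{proof}

\begin{cor}
Suppose that $S$ is empty and $g\geq2$. Let $x_1,\dots,x_k$ satisfy Assumption~\ref{ass}, and suppose that $[x_i-x_j]$ generates a Zariski dense subgroup of $J$ whenever $i\neq j$. Then, for all but finitely many $\chi$, the points $P_\chi(x_1),\dots,P_\chi(x_k)$ are linearly independent over $\ZZ[\zeta_N]$.
\end{cor}

\begin{proof}
Enlarge $K$ so that all $x_i$ are defined over it, and embed $X$ in $J$ using $x_1$. Then $Y$ is a quotient of the pullback of $[N]\colon J\to J$, so $Y$ and the action of $G$ are defined over $K(J[N])$. Let $\beta_i\colon\Gal(\Qbar/K(J[N]))\to J[N]$ be the Kummer homomorphism of $x_i$. In the $\QQ(\zeta_N)$-vector space $A_\chi(\Qbar)\otimes\QQ$, this Galois group acts on $P_\chi(x_i)$ through the character $\chi\circ\beta_i$.

By a theorem of Ribet and Bertrand \cite[Thm.~1]{Ber}, the image of $\beta_i-\beta_j$ has index in $J[N]$ bounded independently of $N$ for $i\ne j$. So the characters $\chi\circ\beta_i$ are distinct for large $N$. By Theorem~\ref{thm:main}, the corresponding eigenvectors are nonzero for large $N$, and hence they are independent.
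\end{proof}

\subsection{Comparison with other approaches}

The usual way to show that a point has infinite order is to bound the torsion by reduction at good primes. This treats one character at a time. Raynaud's theorem~\cite{Ray} gives finiteness in the other direction, for a fixed cover and varying $x$. Results on torsion packets such as \cite{Col89,CTT} start from a point that is torsion in the whole Jacobian. Our hypothesis concerns only one factor, whose dimension can be an arbitrarily small fraction of the genus of $Y$.

Two ideas that we use have a history. McCallum~\cite{McC} computed Coleman integrals on Fermat quotients of prime degree at the prime equal to the degree, and Theorem~\ref{thm:line} is a calculation in the same spirit. Turning a torsion condition into a short linear relation among conjugate points goes back to Boxall and Ribet (see~\cite{BR}). They work with Galois conjugates, whereas Proposition~\ref{prop:principal} works with the covering group.

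Our method has some limitations. We do not describe the exceptional characters when Assumption~\ref{ass} fails. The finite set in Theorem~\ref{thm:main} depends on $x$, and the compactness argument in Proposition~\ref{prop:place} gives no explicit bound for it. For covers of the line, Theorem~\ref{thm:line} can give complete answers, as the following examples show.

\section{Examples}\label{sec:examples}

\subsection{The Fermat curves}

Let $U=\PP^1\setminus\{0,1,\infty\}$. The characters with $A_\chi\neq0$ are those of the curves
\[
w^N=t^a(1-t)^b,\qquad 0<a,b<N,\quad a+b\neq N,\quad\gcd(N,a,b)=1.
\]
We take $x=\eta$, a primitive sixth root of unity. Both $\eta$ and $1-\eta=\bar\eta$ are units, and the sum in Theorem~\ref{thm:line} is $a\bar\eta-b\eta$. Since $\eta,\bar\eta$ is a basis of $\ZZ[\eta]$, this sum is not divisible by any prime factor of $N$.

If $N$ has a prime factor $p\neq3$, then $p$ is unramified in $\ZZ[\eta]$, so the sum is a unit at some place above $p$. If $N=3^n$, then its absolute value is at least $3^{-1/2}$, and $3^{-1}\geq3^{-n+3/4}$ for $n\geq2$. So $P_\chi$ has infinite order whenever $N\neq3$.

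For $N=3$, the cover is the elliptic curve $y^2=x^3+16$. The points above $\eta$ satisfy $x^3=-64$, so they have order $3$.

The Fermat curve $u^M+v^M=1$ is an abelian cover of the line by $t=u^M$. It has $(M-1)(M-2)$ characters with $A_\chi\neq0$, and two of these have order $3$ when $3\mid M$. Corollary~\ref{cor:rank} now gives the following.

\begin{prop}
Let $M\geq3$. The differences of the $M^2$ points with $u^M=\eta$ on the Fermat curve $u^M+v^M=1$ generate a subgroup of its Jacobian of rank
\[
\begin{cases}(M-1)(M-2)&\text{if }3\nmid M,\\ (M-1)(M-2)-2&\text{if }3\mid M.\end{cases}
\]
\end{prop}

All of these points are defined over $\QQ(\zeta_{6M})$. Note that Gross and Rohrlich add a point above $\eta$ to one above $\bar\eta$ in order to descend to $\QQ$. We make no claim about that sum.

\subsection{A family of superelliptic curves over $\QQ$}

Let $s\geq3$ and consider the curves
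\[
Y_N\colon\quad w^N=t^s+t+1
\]
with the rational point $y=(0,1)$. The roots $e_i$ of the right-hand side are distinct algebraic units with $\sum1/(0-e_i)=1$. So Theorem~\ref{thm:line} applies for every $N\geq2$.

Let $\delta$ be $N$ times the idempotent of $\varepsilon\QQ[G]$. It is invariant under all automorphisms of $G$, so $\delta y$ is defined over $\QQ$, and its class has infinite order by Remark~\ref{rem:field}. We pull back these classes from the curves $Y_M$ with $M\mid N$ and $M>1$. They lie in different isotypic parts of $\Jac(Y_N)$, so they are independent. Hence the rank of $\Jac(Y_N)(\QQ)$ is at least the number of divisors of $N$ minus one.

\subsection{The incomplete beta function}

For positive rational numbers $\alpha,\beta$ with $\alpha+\beta<1$, we consider
\[
I_x(\alpha,\beta)=\frac{\int_0^xt^{\alpha-1}(1-t)^{\beta-1}\,dt}{\int_0^1t^{\alpha-1}(1-t)^{\beta-1}\,dt},
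\]
with any choice of path from $0$ to $x$ in the numerator. Note that $I_{1/2}(\alpha,\alpha)=1/2$ for the straight path and all $\alpha$. At irrational points there is no such family. The passage from torsion to transcendence below is a standard use of W\"ustholz's theorem, as in Wolfart's work on hypergeometric values~\cite{Wol}.

\begin{prop}\label{prop:beta}
Let $x$ be an irrational algebraic number. Then $I_x(\alpha,\beta)$ is transcendental for all but finitely many pairs $(\alpha,\beta)$ as above.
\end{prop}

\begin{proof}
Write $\alpha=a/N$ and $\beta=b/N$ with $N$ minimal, and let $\chi$ be the character of $w^N=t^a(1-t)^b$. Distinct pairs give distinct characters. So by Example~\ref{ex:ass} and Theorem~\ref{thm:main}, it suffices to show that $P_\chi$ is torsion if $\lambda=I_x(\alpha,\beta)$ is algebraic.

The integrand is the holomorphic form $\omega=w\,dt/(t(1-t))$ on $Y$. Any point above $0$ or $1$ is fixed by some $\sigma_\ell$, so it is killed by $\varepsilon$. Applying $\varepsilon$ to lifts of the two paths therefore gives a logarithm $u\in\Lie(A_\chi)\otimes\CC$ of $P_\chi$ and a period $c\in H_1(A_\chi,\ZZ)$ such that
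\[
\omega(u)=\lambda\,\omega(c),\qquad\omega(c)\neq0.
\]

The analytic subgroup theorem~\cite{Wus} says that if a logarithm of an algebraic point of a commutative algebraic group over $\Qbar$ lies in a subspace defined over $\Qbar$, then it lies in the Lie algebra of an algebraic subgroup tangent to that subspace. So $(u,c)$ lies in the Lie algebra of a nonzero abelian subvariety $H\subset A_\chi^2$ on which $(\omega,-\lambda\omega)$ vanishes.

The space $H_1(A_\chi,\QQ)$ is a line over $\QQ(\zeta_N)$ and $\omega$ is an eigenform, so $\omega$ is injective on this space. It follows that $H_1(H,\QQ)$ is contained in the set of pairs $(\mu c',c')$ for a single $\mu\in\QQ(\zeta_N)$. Since $H_1(H,\QQ)$ spans the Lie algebra of $H$ over $\mathbf{R}$, we get $u=\mu c$. Thus $u\in H_1(A_\chi,\QQ)$, and $P_\chi$ is torsion.
\end{proof}

As a concrete case, let $x=(\sqrt5-1)/2$ and put $\varphi=1/x$. Both $x$ and $1-x=x^2$ are units. The sum in Theorem~\ref{thm:line} is $a\varphi-b\varphi^2$, and $\varphi,\varphi^2$ is a basis of $\ZZ[\varphi]$. If $N$ has a prime factor $p\neq5$, then the sum is a unit at some place above $p$. If $N=5^n$, then its absolute value is at least $5^{-1/2}$, and $5^{-1}\geq5^{-n+5/8}$ for $n\geq2$. By the proof of Proposition~\ref{prop:beta}, the number $I_x(\alpha,\beta)$ is therefore transcendental whenever the least common denominator of $\alpha$ and $\beta$ is different from $5$.

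\end{document}
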